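\documentclass[preprint,12pt]{elsarticle}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newdefinition{defi}{Definition}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Res{\operatorname{Res}}

\begin{document}
\begin{frontmatter}

\title{Integrable real homogeneous potentials of degree $-1$\\ in any dimension with arbitrary eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify, in every dimension, the meromorphically integrable real homogeneous potentials of degree $-1$ which have a Darboux point and are algebraic or, more generally, have moderate singularities along an algebraic hypersurface. They are the orthogonal sums of Kepler potentials. Nothing is assumed on the eigenvalues of the Hessian matrix, and the Darboux point may be complex, isotropic or degenerate. It is not needed when the first integrals are rational in the momenta, but an example shows that it is needed in general. We also prove that the Kepler potential is the only integrable potential of degree $-1$ which is real analytic on $\R^n\setminus\{0\}$.
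\end{abstract}

\begin{keyword}
Homogeneous potential \sep Liouville integrability \sep Darboux point \sep Scattering map \sep Analytic continuation
\end{keyword}

\end{frontmatter}

To list the Liouville integrable members of a class of potentials, one has to exclude first integrals of unbounded complexity. Since Ziglin \cite{Z}, this is done by studying how solutions branch in complex time, usually through the Galois groups of variational equations \cite{MRS}. For a homogeneous potential $V$ of degree $-1$ and a point $c$ with $\nabla V(c)=-c$, the first variational equation forces the eigenvalues of $\nabla^2V(c)$ into the set $\{-1,0,2,5,9,14,\dots\}$ \cite{MR}. This set is infinite, and each choice of eigenvalues leads to its own higher variational equations.

In the plane, Combot \cite{C} settled the eigenvalues $-1,0,2$ when $c_1^2+c_2^2\neq0$. Up to rotation, the integrable potentials are then $a/q_1+b/q_2$, $a/r$ and Hietarinta's complex potential $aq_1/(q_1\pm iq_2)^2$. He deduced that $a/r$ is the only one which is real analytic on $\R^2\setminus\{0\}$. He also excluded the eigenvalues $5,9,14,20$ by computer, and conjectured that no larger one occurs. Other work gives the conditions of order $2$ in any dimension \cite{C2} and of order $3$ in the plane \cite{CK}. It also treats real analytic planar potentials of other negative degrees \cite{Cm}, some pairs of eigenvalues in dimension $3$ \cite{Cn}, and several $n$ body problems \cite{Cn,MPC}.

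Here we remove the restrictions on the dimension and on the eigenvalues for a large class of real potentials. We write $x\cdot y=\sum x_iy_i$ on $\C^n$, and $|x|$ for a square root of $x\cdot x$. A \emph{cone} is a connected complex manifold $\Omega$ with a locally biholomorphic map $q:\Omega\to\C^n\setminus\{0\}$ and a holomorphic action of $\C^*$, in which $\alpha$ multiplies $q$ by $\alpha^{k_0}$ for a fixed integer $k_0\geq1$. This covers the homogeneous open sets of algebraic varieties used in \cite{C,Ca}. A cone may be arbitrarily thin, and we denote its points by their images.

A \emph{potential} is a holomorphic function $V$ on a cone which is homogeneous of degree $-1$ in $q$. It is \emph{meromorphically integrable} if $H=\frac12p\cdot p-V(q)$ has $n$ functionally independent first integrals in involution, meromorphic on $\C^n\times\Omega$. It is \emph{real} if, near some point of $\Omega$ lying over $\R^n$, it takes real values at real points. A \emph{Darboux point} is a point $c\in\Omega$ with $\nabla V(c)\in\C c$.

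\begin{defi}\label{deftame}
A potential $V$ is \emph{tame} if there are a squarefree homogeneous polynomial $\Delta$, with zero set $D$, and an integer $N$ such that
\begin{itemize}
\item $V$ can be continued analytically along every path of $\C^n\setminus D$;
\item on each affine line not contained in $D$, each branch of $\Delta^NV$ is bounded near each point of $D$, in every sector of finite opening.
\end{itemize}
\end{defi}

Every algebraic potential is tame. Logarithms and complex powers of algebraic functions may also appear.

\begin{defi}
A \emph{Kepler sum} is a potential
$$V=\frac{a_1}{|q_{(1)}|}+\dots+\frac{a_m}{|q_{(m)}|},\qquad m\geq0,\quad a_j\in\R^*,$$
where $q=q_{(0)}+\dots+q_{(m)}$ according to an orthogonal decomposition $\R^n=E_0\oplus\dots\oplus E_m$. The space $E_0$ may be zero. When $\dim E_j=1$, the function $|q_{(j)}|$ is a linear form.
\end{defi}

We prove the following results.

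\begin{thm}\label{main1}
Let $n\geq2$, and let $V$ be real analytic on $\R^n\setminus\{0\}$ and homogeneous of degree $-1$. If $V$ is meromorphically integrable on a cone containing $\R^n\setminus\{0\}$, then $V=a/|q|$ with $a\in\R$.
\end{thm}

\begin{thm}\label{main2}
A real tame potential with a Darboux point, in any dimension, is meromorphically integrable if and only if it is a Kepler sum.
\end{thm}

\begin{thm}\label{main3}
A real tame potential, in any dimension, is meromorphically integrable with first integrals rational in $p$ if and only if it is a Kepler sum.
\end{thm}

At a point with $\nabla V(c)=-c$, the eigenvalues of a Kepler sum lie in $\{-1,0,2\}$. For real tame potentials, the spectral hypothesis of \cite{C} is therefore a consequence of integrability. On the other hand, the planar classification of \cite{C} needs neither reality nor tameness, so Theorem \ref{main2} does not contain all of it.

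\bigskip
Section \ref{secEnd} defines complex scattering maps and a condition on them.\\
Section \ref{secInt} shows that integrability implies this condition, even far from the cone on which the first integrals are given.\\
Section \ref{secNeg} applies the condition to a homothetic orbit and proves Theorem \ref{main1}.\\
Section \ref{secFan} sets up an induction on the dimension for potentials with a family of invariant hyperplanes.\\
Section \ref{secNo} treats the remaining potentials and proves Theorems \ref{main2} and \ref{main3}.

\section{Introduction to complex scattering maps}\label{secEnd}

We study the equation
\begin{equation}\label{newton}
\ddot q=\epsilon\nabla V(q),\qquad\epsilon\in\C .
\end{equation}
For $\epsilon=\eta^2\neq0$, a first integral $I(p,q)$ of $H$ gives the first integral $I(\dot q/\eta,q)$ of \eqref{newton}. The logarithmic term in the next lemma goes back to Chazy \cite{Ch}. The real scattering map that it defines for the $n$ body problem is studied in \cite{DMMY}.

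\begin{lem}\label{lemend}
For $(v,b,\epsilon)\in\Omega\times\C^n\times\C$, equation \eqref{newton} has a unique solution
\begin{equation}\label{chazy}
q(t;v,b)=vt+b-\epsilon\nabla V(v)\ln t+\rho(t)
\end{equation}
with $\rho\to0$ as $t\to+\infty$. It is holomorphic in $(v,b,\epsilon)$ and in $t$, for $t$ large with bounded argument. For fixed $t$, the map $(b,v)\mapsto(q,\dot q)$ is symplectic. Moreover, as points of $\Omega$,
\begin{equation}\label{shift}
\begin{split}
q(t+s;v,b)&=q(t;v,b+sv),\\
q(e^{2i\pi k_0}t;v,b)&=q(t;v,b-2i\pi k_0\epsilon\nabla V(v)).
\end{split}
\end{equation}
\end{lem}

Here $q(t)\in\Omega$ is obtained by letting $t^{1/k_0}$ act on the point $q(t)/t$, which is close to $v$.

\begin{proof}
Since $\nabla V$ has degree $-2$, the problem is equivalent to
$$\rho(t)=\epsilon\int_t^\infty\frac{s-t}{s^2}\bigl(\nabla V(q(s)/s)-\nabla V(v)\bigr)ds,$$
the integral being taken along a ray. Consider the unit ball of bounded holomorphic functions on $\{|t|>T,\ |\arg t|<\theta\}$. For large $T$, the right side maps this ball into itself with Lipschitz constant $O(1/T)$, locally uniformly in the parameters. This gives existence, uniqueness and holomorphy, together with the bounds $\rho=O(t^{-1}\ln t)$ and $\dot\rho=O(t^{-2}\ln t)$.

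By Cauchy's inequalities, the derivatives in the parameters satisfy the same bounds. As $\nabla^2V(v)$ is symmetric, we obtain
$$\sum dq_i\wedge d\dot q_i=\sum db_i\wedge dv_i+O(t^{-1}\ln t).$$
The left side does not depend on $t$, so the error vanishes. Uniqueness gives \eqref{shift}.
\end{proof}

We say that a solution has the \emph{end} $(v,b)$ along a ray of the $t$-plane if it has the form \eqref{chazy} there. Suppose that a solution, continued along a path of the $t$-plane, goes from an end $(v,b)$ to an end $(v',b')$. Both pairs are canonical coordinates on the space of nearby solutions. They are related by a germ of symplectic map $(v,b)\mapsto(v',b')$, holomorphic in $\epsilon$, which we call a \emph{scattering map}. It satisfies $v'\cdot v'=v\cdot v$, and $v'$ is unchanged by $b\mapsto b+sv$.

For a function of $b$ and a vector $u$, we write $\partial_u=u\cdot\partial/\partial b$.

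\begin{defi}
The potential $V$ satisfies the \emph{scattering condition} on $\Omega$ if $\{V(v),V(v')\}=0$ for all $\epsilon\neq0$ and all scattering maps. Equivalently,
\begin{equation}\label{cond}
u'\cdot\partial_uv'=0,\qquad\hbox{where } u=\nabla V(v),\quad u'=\nabla V(v').
\end{equation}
A tame potential satisfies the condition \emph{globally} if, for some $D$ as in Definition \ref{deftame}, identity \eqref{cond} holds for all branches of $V$ and all solutions which avoid $D$ and have $v,v'\notin D$.
\end{defi}

\section{First integrals on cones}\label{secInt}

\subsection{Darboux points}

By \eqref{shift}, a first integral is periodic in $b$. We use a Darboux point as a place where the period tends to zero.

\begin{lem}\label{lemper}
Let $M$ be a connected complex manifold, and let $w:M\to\C^n$ be holomorphic with $w(\mu_0)=0$ for some $\mu_0$. If $F$ is meromorphic on $M\times\C^n$ and $F(\mu,b+w(\mu))=F(\mu,b)$, then $\partial_wF=0$.
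\end{lem}

\begin{proof}
Write $F=f/g$ near $(\mu_0,0)$. For $z\in\C$, consider the germ at this point of
$$f(\mu,b+zw(\mu))\,g(\mu,b)-g(\mu,b+zw(\mu))\,f(\mu,b).$$
Its Taylor coefficients are polynomials in $z$, because $w(\mu_0)=0$. They vanish for $z\in\mathbb Z$, hence identically. We differentiate at $z=0$.
\end{proof}

\begin{prop}\label{proploc}
Let $V$ be meromorphically integrable on $\Omega$. Assume that $V$ has a Darboux point, or that the first integrals are rational in $p$. Then $V$ satisfies the scattering condition on $\Omega$.
\end{prop}

\begin{proof}
Let $I$ be one of the $n$ first integrals, and put $\epsilon=\eta^2$. The value
$$F(\eta,v,b)=I\bigl(\dot q(t;v,b)/\eta,\;q(t;v,b)\bigr)$$
does not depend on the large time $t$. It is meromorphic on $\C^*\times\Omega\times\C^n$, and on $\C\times\Omega\times\C^n$ if $I$ is rational in $p$. By \eqref{shift}, we have $\partial_vF=0$, and for each $\alpha\in\C$ the function $F$ has the period
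$$w=2i\pi k_0\eta^2(\nabla V(v)-\alpha v).$$
This period vanishes at $\eta=0$. For a suitable $\alpha$, it also vanishes at the Darboux point. Under either hypothesis, Lemma \ref{lemper} gives
\begin{equation}\label{flat}
\nabla V(v)\cdot\frac{\partial F}{\partial b}=0 .
\end{equation}
So the Hamiltonian field of $V(v)$ is tangent to the common levels of the first integrals. The same holds for $V(v')$ at a second end. These levels are Lagrangian on a dense open set, and thus $\{V(v),V(v')\}=0$.
\end{proof}

\subsection{Continuation of first integrals}

We need two classical facts. Let $W_0\subset W$ be non-empty domains of $\C^n$ and let $P\subset\C^n$ be a ball. By a theorem of Hartogs \cite{H}, a holomorphic function on $(P\times W)\cup(\C^n\times W_0)$ extends to $\C^n\times W$. By \cite{KS}, a meromorphic function on any domain of a complex affine space is a quotient of two holomorphic functions. So meromorphic functions extend in the same way.

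\begin{lem}\label{lemext}
Let $V$ be holomorphic on a ball $B$, and let $B_0\subset B$ be a smaller ball. A first integral $I$ meromorphic on $\C^n\times B_0$ extends meromorphically to $\C^n\times B$.
\end{lem}

\begin{proof}
Let $q^0$ be the centre of $B_0$, and let $q^1\in B\setminus\{q^0\}$. Choose a complex affine function $\tau$ with $\tau(q^0)=0$ and $\tau(q^1)=1$. Let $W$ be a thin convex neighbourhood of the segment $[q^0,q^1]$. Let $P=\lambda P_1$, where $P_1$ is a small ball around $q^1-q^0$ and $\lambda$ is large.

For $(p,q)\in P\times W$, let $\Psi(p,q)$ be the image of $(p,q)$ by the flow at time $-\tau(q)/\lambda$. Its position is $q-\tau(q)p/\lambda+O(\lambda^{-2})$, which lies in $B_0$. The map $\Psi$ is holomorphic, and $I\circ\Psi=I$ for $q$ near $q^0$. So $I\circ\Psi$ extends $I$ to $P\times W$, and the facts above extend it to $\C^n\times W$. These extensions agree, since the sets $W$ are convex and contain $q^0$.
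\end{proof}

\begin{prop}\label{propglob}
Under the hypotheses of Proposition \ref{proploc}, a tame potential satisfies the scattering condition globally.
\end{prop}

\begin{proof}
Start from a point of $\Omega$ which does not lie over $D$. By Lemma \ref{lemext} and the monodromy theorem, the first integrals extend to $\C^n\times\widetilde\Omega$, where $\widetilde\Omega$ is the universal cover of $\C^n\setminus D$. The loop $e^{2i\pi k_0\theta}q$, $0\leq\theta\leq1$, is closed in $\Omega$. The corresponding deck transformation therefore preserves $V$ and the first integrals. They descend to the quotient of $\widetilde\Omega$ by this transformation, which is a cone covering $\C^n\setminus D$.

On this cone, identity \eqref{flat} holds near the starting point, hence everywhere. The last paragraph of the proof of Proposition \ref{proploc} now applies.
\end{proof}

\subsection{Examples}\label{secEx}

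Kepler sums are integrable. On $E_0$ we take the components of $p$. On $E_j$, with orthonormal coordinates, we take the partial energy and the functions $\sum_{k<l\leq d}(q_kp_l-q_lp_k)^2$ for $2\leq d\leq\dim E_j$. These first integrals are polynomial in $p$. They are single valued on $\Omega$, because $a_j/|q_{(j)}|=-q_{(j)}\cdot\nabla V$.

For $n\geq2$ and $m\in\mathbb Q^*$, the potential $(q_1^m+\dots+q_n^m)^{-1/m}$ has a Darboux point on the diagonal with normal eigenvalue $1-m$. Infinitely many of these potentials pass the test of \cite{MR}. By Theorem \ref{main2}, the integrable ones are exactly those with $m\in\{-1,1,2\}$.

Hietarinta's potential shows that reality cannot be omitted from Theorem \ref{main2}. The Darboux point cannot be omitted either. In the plane, put $r=|q|$, $\xi=r+q_1$, $\zeta=r-q_1$ and
$$V=\frac1r\ln\frac{\xi}{\zeta}.$$
This potential is real and tame. It has no Darboux point, since the derivative of $rV$ in the polar angle $\theta$ is $-2/\sin\theta$. In the parabolic coordinates $\xi,\zeta$ we have
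$$(\xi+\zeta)H=2\xi p_\xi^2+2\zeta p_\zeta^2-2\ln\xi+2\ln\zeta .$$
Hence $\xi^{-1}\exp(\xi p_\xi^2-\xi H/2)$ is a first integral. It is holomorphic on $\C^2\times\Omega$ for a thin cone $\Omega$ around $(0,1)$.

\section{Case of negative eigenvalues}\label{secNeg}

Tameness is not used in this section.

\begin{prop}\label{propneg}
Let $V$ satisfy the scattering condition on $\Omega$ and be real near a real unit vector $c$ with $\nabla V(c)=-c$. If $\nabla^2V(c)$ is negative definite on $c^\perp$, then $V=1/|q|$.
\end{prop}

\begin{proof}
Take $\epsilon=-1$ and the real solution $q=\phi(t)c$ with $\phi>0$, $\ddot\phi=\phi^{-2}$ and $\dot\phi\to\pm1$ as $t\to\pm\infty$. Followed from $+\infty$ to $-\infty$, it joins an end with $v=c$ to an end with $v'=-c$.

Vary $b$ along an eigenvector in $c^\perp$ with eigenvalue $\lambda<0$. The variational equation is $\ddot X=-\lambda\phi^{-3}X$, with $X\to1$ and $\dot X\to0$ at $+\infty$. Its solution is positive and strictly convex, so $\dot X(-\infty)<0$. Thus $-\partial v'/\partial b$ restricts on $c^\perp$ to a real positive definite matrix $B$.

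The function $U=|q|V$ has degree $0$, with $U(c)=1$ and $\nabla U(c)=0$. Suppose that it is not constant. Then $U(c+y)=1+P(y)+O(\|y\|^{m+1})$ for $y\in c^\perp$, where $P\neq0$ is a real form of degree $m\geq2$.

Put $v=c+y$. As $B$ is invertible, we can move $b$ by $O(\|y\|)$ so that $v'$ is proportional to $v$. Then $v'=-v$ and $u'=u$. The matrix $\partial v'/\partial b$ kills $v$, and its image is orthogonal to $v'$. Since $|v|u-\nabla U(v)$ is a multiple of $v$, condition \eqref{cond} becomes
$$0=-\nabla U(v)\cdot\frac{\partial v'}{\partial b}\nabla U(v)=\nabla P(y)\cdot B\,\nabla P(y)+O(\|y\|^{2m-1}).$$
So $\nabla P(y)=0$ for all real $y$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
As in \cite{C}, we look at an extremum. Assume that $V\neq0$, and multiply $V$ by a real constant so that its maximum on the unit sphere is $1$. At a point $c$ where it is reached, $\nabla V(c)=-c$ and the eigenvalues on $c^\perp$ are at most $-1$. Propositions \ref{proploc} and \ref{propneg} give $V=1/|q|$ near $c$, hence everywhere.
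\end{proof}

\section{Fans of invariant hyperplanes}\label{secFan}

This section and the next one prove the following statement.

\begin{prop}\label{propmain}
A real tame potential which satisfies the scattering condition globally is a Kepler sum.
\end{prop}

From now on $V$ is such a potential. For $n=1$ we have $V=a/q$, so we assume that $n\geq2$ and that the result holds in dimension $n-1$. The proof has three parts.
\begin{itemize}
\item If $V$ has an algebraic one-parameter family of invariant hyperplanes, then it has a real one (section \ref{secReal}).
\item In that case $V$ is a Kepler sum on each hyperplane, and we show that these sums fit together into a Kepler sum (section \ref{secInd}).
\item If there is no such family, the integrals of $\nabla V$ along lines vanish. This makes $V$ rational, and we then determine its poles (section \ref{secNo}).
\end{itemize}

\subsection{The condition at first order}

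Take a line $b+tv$ with $v\notin D$. Let $\gamma$ be a path of the $t$-plane from $+\infty$ to $+\infty$ along which the line avoids $D$. A branch of $V$ at $v$, continued along $\gamma$, gives a second branch at $v$. Let $u,u'$ be their gradients at $v$. The line solves \eqref{newton} for $\epsilon=0$, and for small $\epsilon$ we get a scattering map with
$$v'=v+\epsilon M_\gamma+O(\epsilon^2),\qquad M_\gamma(b)=\int_\gamma\nabla V(b+tv)\,dt .$$
The term of order $\epsilon$ in \eqref{cond} is
\begin{equation}\label{first}
\int_\gamma u'\cdot\nabla^2V(b+tv)\,u\;dt=0 .
\end{equation}

\subsection{Reduction to real fans}\label{secReal}

\begin{defi}
A \emph{fan} of a branch of $V$ at a point $q^0\notin D$ is a germ at $s_0$ of an algebraic function $\nu(s)\in\C^n$ such that $\nu(s_0)\neq0$, $\nu(s_0)\cdot q^0=0$, $\nu'(s_0)\cdot q^0\neq0$ and, near $(s_0,q^0)$,
$$\nu(s)\cdot q=0\quad\Longrightarrow\quad\nu(s)\cdot\nabla V(q)=0 .$$
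The fan is \emph{real} if $q^0$, $s_0$, the function $\nu$ and the branch are all real.
\end{defi}

For example, invariance under the rotations of a plane gives a fan.

\begin{lem}\label{lemreal}
If a branch of $V$ has a fan, then $V$ has a real fan.
\end{lem}

\begin{proof}
The equation $\nu(s)\cdot q=0$ defines an algebraic function $s(q)$. The vector field $A=\nu(s(q))$ kills $V$ and $q\cdot q$. By analytic continuation, we obtain a fan, possibly complex, of the real branch at a generic real point $q^0$. Let $\mu(\sigma)=\overline{\nu(\bar\sigma)}$ be the conjugate fan, with function $\sigma(q)$ and vector field $B=\mu(\sigma(q))$.

If $A\wedge B\equiv0$, the hyperplane of the fan through each real point is real. We parametrize the hyperplanes by a real transversal line and normalize one coordinate of $\nu$ to $1$. This gives a real fan.

Otherwise we may assume that $A$ and $B$ are independent at $q^0$. Let $\mathcal O$ be the ring of holomorphic germs at $q^0$, and let $\mathcal T$ be the $\mathcal O$-module of vector fields killing $V$ and $q\cdot q$. It is closed under brackets. The germs $\alpha=\nu'(s)\cdot q$ and $\beta=\mu'(\sigma)\cdot q$ are units, and
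$$ds=-\frac{A\cdot dq}{\alpha},\qquad d\sigma=-\frac{B\cdot dq}{\beta},\qquad[A,B]=(A\cdot B)\Bigl(\frac{\nu'}{\alpha}-\frac{\mu'}{\beta}\Bigr).$$
As $A\cdot B>0$ at $q^0$, the modules $\mathcal T+\mathcal O\nu'$ and $\mathcal T+\mathcal O\mu'$ are equal. We call this module $\mathcal M$.

At $q^0$, the vectors $A,B$ span the complexification of a real plane, so their Gram matrix is invertible. Hence there is $X\in\mathcal OA+\mathcal OB$ with $Xs=1$ and $X\sigma=0$. Denote by $X(Y)$ the componentwise derivative of a field $Y$ along $X$. For $Y\in\mathcal T$, the field $X(Y)=[X,Y]+Y(X)$ lies in $\mathcal M$, because $Y(X)$ is a combination of $\nu,\mu,\nu',\mu'$. Also $X(g\mu')=(Xg)\mu'$ for $g\in\mathcal O$. So $\mathcal M$ is stable under $X$ and contains all the derivatives $\nu^{(k)}(s)$. By symmetry it contains all the $\mu^{(k)}(\sigma)$.

Let $E$ be the vector space spanned by the values of $\nu$ and $\mu$. Finitely many of these derivatives form a basis of $E$ near $q^0$, so $\mathcal M$ contains the constant fields of $E$. This space is stable under conjugation, and thus contains two independent real vectors $e,e'$. The field $(e\cdot q)e'-(e'\cdot q)e$ lies in $\mathcal M$ and is orthogonal to $q$. Since $\alpha\neq0$, it lies in $\mathcal T$. Therefore $e+se'$ is a real fan at any nearby real point with $e'\cdot q\neq0$.
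\end{proof}

\subsection{The induction step}\label{secInd}

\begin{lem}\label{lemind}
If $V$ has a real fan, then $V$ is a Kepler sum.
\end{lem}

\begin{proof}
We normalize $s_0=0$ and $\nu\cdot\nu=1$, and put $\nu_0=\nu(0)$ and $\Sigma=\nu_0^\perp$. The restriction $f$ of $V$ to $\Sigma$ is real and tame. The identity $\nu_0\cdot\nabla V=0$ persists along all paths of $\Sigma\setminus D$. So solutions for $f$ are solutions for $V$, with the same ends, and $f$ satisfies the scattering condition globally. By induction,
$$f(y)=\sum_{j=1}^m\frac{a_j}{|y_{(j)}|},\qquad\Sigma\cap\R^n=E_0\oplus\dots\oplus E_m .$$

Let $\kappa=\nu'(0)$, a non-zero real vector of $\Sigma$. Define rotations $R(s)$ by
$$R'=(\nu'\nu^T-\nu\nu'^T)R,\qquad R(0)=\mathrm{Id}.$$
Then $R(s)\nu_0=\nu(s)$. For $y\in\Sigma$, the curve $R(s)y$ has velocity $-(\nu'\cdot Ry)\nu$. Hence, for $y$ near $q^0$,
\begin{equation}\label{monge}
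V(R(s)y)=f(y).
\end{equation}
Differentiating $\nu(s)\cdot\nabla V(R(s)y)=0$ at $s=0$ gives
$$\nu_0\cdot\nabla^2V(y)\,\nu_0=\frac{\kappa\cdot\nabla f(y)}{\kappa\cdot y}.$$

Take generic $b,v\in\Sigma$. Let $\gamma$ go from infinity around a point $t_0$ and back, where $f(b+tv)$ is single valued around $t_0$. Then $u'=u=\nabla f(v)$. We differentiate \eqref{first} twice with respect to $b$ in the direction $\nu_0$, and obtain
\begin{equation}\label{edge}
\partial_u^2\,\underset{t=t_0}{\Res}\;\frac{\kappa\cdot\nabla f(b+tv)}{\kappa\cdot(b+tv)}=0 .
\end{equation}

We claim that $\kappa$ lies in one of the spaces $E_j$. If not, there is $j\geq1$ with $\kappa_{(j)}\neq0$ and $\kappa\neq\kappa_{(j)}$. We show that the vector
$$w=u-\frac{\kappa\cdot u}{\kappa\cdot v}\,v$$
then satisfies $w_{(j)}=0$.

\emph{Case $\dim E_j=1$.} We regard components in $E_j$ as scalars and take $t_0=-b_{(j)}/v_{(j)}$. The residue in \eqref{edge} is
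$$\frac{a_j\kappa_{(j)}\,(\kappa\cdot v)}{\bigl(v_{(j)}\,\kappa\cdot b-b_{(j)}\,\kappa\cdot v\bigr)^2}.$$
So \eqref{edge} gives $v_{(j)}\,\kappa\cdot u=u_{(j)}\,\kappa\cdot v$, which means that $w_{(j)}=0$.

\emph{Case $\dim E_j\geq2$.} We take $t_0=-\kappa\cdot b/\kappa\cdot v$. Then \eqref{edge} says that a branch of the function
$$\sum_{i=1}^m a_i\,\frac{\kappa_{(i)}\cdot y_{(i)}}{|y_{(i)}|^3},\qquad y\in\Sigma\cap\kappa^\perp,$$
has zero second derivative along $w$. Choose any isotropic $y_{(j)}$ with $\kappa_{(j)}\cdot y_{(j)}\neq0$. Since $\kappa\neq\kappa_{(j)}$, it can be completed to a point $y\in\Sigma\cap\kappa^\perp$ at which the other terms are holomorphic. The most singular term of the second derivative at this point is
$$15a_j(\kappa_{(j)}\cdot y_{(j)})(w_{(j)}\cdot y_{(j)})^2\,|y_{(j)}|^{-7},$$
so $w_{(j)}\cdot y_{(j)}=0$. As $\kappa_{(j)}$ is real and non-zero, these isotropic vectors span $E_j\otimes\C$. Thus $w_{(j)}=0$.

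Now $u_{(i)}=-\lambda_iv_{(i)}$, with $\lambda_0=0$ and $\lambda_i=a_i/|v_{(i)}|^3$ for $i\geq1$. The equation $w_{(j)}=0$ reads
$$\lambda_j\sum_{i\neq j}\kappa_{(i)}\cdot v_{(i)}=\sum_{i\neq j}\lambda_i\,\kappa_{(i)}\cdot v_{(i)} .$$
The left side depends on $v_{(j)}$ and the right side does not. This proves the claim.

By \eqref{monge}, the same argument applies to $\nu(s)^\perp$ for each small real $s$. So the non-zero vector $\kappa(s)=R(s)^{-1}\nu'(s)$ lies in some $E_j$, and $j$ is constant by continuity. We have $R^{-1}R'=\kappa(s)\nu_0^T-\nu_0\kappa(s)^T$. Therefore $R(s)$ preserves $E_j\oplus\R\nu_0$ and is the identity on the other $E_i$. The points $R(s)y$ fill a neighbourhood of $q^0$. By \eqref{monge}, $V$ is the Kepler sum obtained from $f$ by replacing $E_j$ with $E_j\oplus\R\nu_0$.
\end{proof}

\section{Case without fans}\label{secNo}

In sections \ref{secRig} to \ref{secPole}, we assume that no branch of $V$ has a fan.

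\subsection{A rigidity result}\label{secRig}

For $v\notin D$, the polynomial $\Delta(b+tv)$ in $t$ has the leading coefficient $\Delta(v)\neq0$. Let $\delta(b,v)$ be the squarefree part of its discriminant. Since $\Delta$ is squarefree, $\delta(\cdot,v)$ is not identically zero.

\begin{lem}\label{lemrig}
The following holds for almost all $v$. Let $u,u'$ be the gradients at $v$ of two branches of $V$. Let $G(b)$ be a germ, homogeneous of degree $-1$, which can be continued along all paths in $\{\delta(\cdot,v)\neq0\}$. If $\partial_u\partial_{u'}G=0$, then $G=0$.
\end{lem}

\begin{proof}
We first show that $\partial_u\delta$, with $u=\nabla V(v)$, cannot vanish on an open piece $\mathcal Z$ of the hypersurface $\{\delta=0,\ v\notin D\}$. Suppose that it does. After shrinking $\mathcal Z$, it is smooth and $\partial\delta/\partial b\neq0$ on it. Then $u$ is tangent to its slices $\mathcal Z_v$.

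Each point of $\mathcal Z$ has the form $(x-tv,v)$ with $\Delta(x)=0$ and $\nabla\Delta(x)\cdot v=0$. The set of these pairs $(x,v)$ has dimension at most $2n-2$, while $\dim\mathcal Z=2n-1$. By Sard's theorem, an open part of $\mathcal Z$ is parametrized biholomorphically by $t$ and by a smooth piece of this set of dimension $2n-2$. There are two possibilities.
\begin{itemize}
\item The piece is open in $S\times\C^n$, where $S$ is a manifold of dimension $n-2$ of singular points of $D$. The tangent space of $\mathcal Z_v$ is then $T_xS+\C v$. Fix $x$ and let $v$ vary. The hyperplanes containing $T_xS$ form a fan.
\item The point $x$ is a smooth point of $D$. The tangent space of $\mathcal Z_v$ is then $\nabla\Delta(x)^\perp$. As the projection to $v$ is a submersion, there is an algebraic curve $x(s)$ in $D$ through $x$ with $\frac{d}{ds}\nabla\Delta(x(s))\cdot v\neq0$. Then $\nu(s)=\nabla\Delta(x(s))$ is a fan.
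\end{itemize}
Both are excluded, so the set $\{\delta=\partial_u\delta=0\}$ has codimension at least $2$. There are at most countably many branches. So for almost all $v$ and all choices of $u,u'$, both vectors are transversal to $\{\delta(\cdot,v)=0\}$ outside a set of codimension at least $2$ in $\C^n$.

We now extend $G$ across a transversal point. This is an elementary instance of continuation across a non-characteristic hypersurface (compare \cite{Ze}). Use the coordinates $b=h+zu$, with $h$ on the hypersurface. For any branch of $G$, the function $g=\partial_{u'}G$ does not depend on $z$, so it is holomorphic across $z=0$. In the coordinates $b=h+zu'$, the function $G-\int_0^zg\,dz$ does not depend on $z$. So $G$ is holomorphic across $z=0$ as well.

Loops around such points generate the fundamental group of $\{\delta(\cdot,v)\neq0\}$. Thus $G$ is single valued and holomorphic outside codimension $2$, hence entire. An entire function of degree $-1$ is zero.
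\end{proof}

\subsection{Application at first order}

\begin{lem}\label{lemrat}
All the integrals $M_\gamma$ vanish. Moreover $V=\sum V_j$ with
$$V_j=\frac{P_j(q)}{(\ell_j\cdot q)^{k_j}},$$
where the vectors $\ell_j$ are pairwise non-proportional, and $P_j$ is a form of degree $k_j-1$ which is not divisible by $\ell_j\cdot q$.
\end{lem}

\begin{proof}
The function $M_\gamma$ has degree $-1$ in $b$. It can be continued along all paths in $\{\delta(\cdot,v)\neq0\}$ by deforming $\gamma$. The gradient of \eqref{first} in $b$ is $\partial_u\partial_{u'}M_\gamma=0$. By Lemma \ref{lemrig} and continuity, $M_\gamma=0$.

Euler's relation gives $b\cdot\nabla V(b+tv)=-\frac{d}{dt}\bigl(tV(b+tv)\bigr)$. So $b\cdot M_\gamma$ is the difference of the values at $v$ of the two branches joined by $\gamma$, and these branches coincide. By Zariski's theorem \cite[Ch.~4]{Di}, the loops in a generic projective line generate the fundamental group of the complement of a projective hypersurface. Hence $V$ is single valued. By tameness, $\Delta^NV$ is entire, and so $V$ is rational.

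Let $D_j$ be the irreducible components of the polar set of $V$, and $m_j$ their degrees. Since $M_\gamma=0$, the residues of $V(b+tv)dt$ do not depend on $b$. The $m_j$ poles lying on $D_j$ are permuted transitively when $b$ varies, so they have the same residue $V_j(v)$. This is a rational function of degree $-1$. It is holomorphic for $v\notin D_j$, and the residue theorem gives $V=\sum m_jV_j$.

Let $v$ be near a generic point of $D_j$, and let $b$ be transversal to $D_j$ there. With $s=1/t$, we have $V(b+tv)dt=-V(v+sb)\,ds/s$. In a small fixed disc this form has two poles, with residues $-V(v)$ and $V_j(v)$. Their sum is a contour integral, so $V-V_j$ is holomorphic at the generic point of $D_j$. So is $V-m_jV_j$. As $V$ has a pole there, $m_j=1$.
\end{proof}

\subsection{Application at second order}

For a generic line, put
$$\psi_j(t)=\int_\infty^t\nabla V_j(b+\tau v)\,d\tau,\qquad\psi=\sum\psi_j,\qquad t_j=-\frac{\ell_j\cdot b}{\ell_j\cdot v}.$$
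The integrand is $O(\tau^{-2})$ and its only pole is $t_j$, so it has no residue. Thus $\psi_j$ is rational, it is $O(1/t)$, and its only pole is $t_j$.

\begin{lem}\label{lemsecond}
The residues $T_{ij}=\Res_{t=t_j}\psi_i\cdot\psi_j$ all vanish, and the vectors $\ell_j$ can be chosen real.
\end{lem}

\begin{proof}
Let $\gamma$ go from infinity around $t_j$ and back. Write the solution \eqref{chazy} as $b+tv+\epsilon\chi(t)+O(\epsilon^2)$. Then $\dot\chi=\psi$ and $\chi=O(\ln t)$. The matrix $\partial\psi/\partial b$ is a symmetric primitive of $\nabla^2V(b+tv)$, and it is $O(t^{-2})$. Using $M_\gamma=0$ and integrating by parts, we get
$$v'-v=\epsilon^2\int_\gamma\nabla^2V(b+tv)\chi\,dt+O(\epsilon^3)=-\frac{\epsilon^2}{2}\frac{\partial G}{\partial b}+O(\epsilon^3),$$
where $G=\int_\gamma\psi\cdot\psi\,dt$. Condition \eqref{cond} gives $\partial_u^2G=0$. As $G$ has degree $-1$ in $b$, Lemma \ref{lemrig} gives $G=0$. The residue theorem gives $T_{jj}=0$ and $T_{ij}=-T_{ji}$. Therefore $\sum_iT_{ij}=0$ for each $j$.

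Let $i\neq j$. The function $T_{ij}$ is a polynomial in $b$, $v$ and the inverses of
$$\ell_i\cdot v,\qquad\ell_j\cdot v,\qquad d_{ij}=(\ell_i\cdot b)(\ell_j\cdot v)-(\ell_j\cdot b)(\ell_i\cdot v).$$
No other term of $\sum_kT_{kj}$ has a pole along $\ell_i\cdot v=0$, so $T_{ij}$ has none. By antisymmetry it has none along $\ell_j\cdot v=0$ either. So $Q=d_{ij}^mT_{ij}$ is a polynomial for some $m$.

The polynomial $Q$ has degree $m-1$ in $b$ and $m-3$ in $v$, and it is killed by $v\cdot\partial/\partial b$. The operators $v\cdot\partial/\partial b$ and $b\cdot\partial/\partial v$ generate $\mathfrak{sl}_2$, which acts on the finite dimensional space of forms of degree $2m-4$. If $Q\neq0$, it is a highest weight vector of weight $-2$, which is impossible. So $T_{ij}=0$.

The rational function $V$ has real coefficients. Suppose that $\ell_j$ is not a multiple of a real vector. Then the conjugate of $V_j$ is some $V_i$ with $i\neq j$. For generic real $b,v$, the poles $t_j$ and $t_i=\bar t_j$ lie on opposite sides of the real axis. Hence
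$$2\pi|T_{ij}|=\int_{\R}\psi_j\cdot\overline{\psi_j}\,dt>0,$$
a contradiction.
\end{proof}

\subsection{The order of the poles}\label{secPole}

A multiple pole is detected by solutions which pass very close to it.

\begin{lem}\label{lempole}
We have $k_j=1$ for all $j$.
\end{lem}

\begin{proof}
Suppose that $k=k_j\geq2$. Take real orthonormal coordinates $q=(x,y)$ with $x$ proportional to $\ell_j\cdot q$. Near a generic point $(0,y^*)$, the set $D$ is $\{x=0\}$ and
$$V=g(y)x^{-k}+O(x^{1-k}),$$
where $g$ is a form of degree $k-1$ with $g(y^*)\neq0$. Fix $v=(v_x,v_y)\notin D$, and put $\epsilon=\eta^k$ with $\eta>0$ small. Let $(p_x,p_y)=\dot q$. At energy $h$, with $x$ as the independent variable, equation \eqref{newton} becomes
\begin{equation}\label{wall}
\frac{dy}{dx}=\frac{p_y}{p_x},\qquad\frac{dp_y}{dx}=\frac{\epsilon\nabla_yV}{p_x},\qquad p_x^2=2h-p_y\cdot p_y+2\epsilon V .
\end{equation}
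At a given $x$, we describe an orbit by
$$h,\qquad p_y,\qquad z=y-\frac{x\,p_y}{\sqrt{2h-p_y\cdot p_y}},$$
the root being close to $v_x$. At an end, we use the corresponding quantities $v\cdot v/2$, $v_y$ and $z=b_y-b_xv_y/v_x$. For $\epsilon=0$ these data are constant. We let them vary in a small fixed complex neighbourhood of the data of the line through $(0,y^*)$ with velocity $v$.

\emph{Approach to the pole.} Fix $x_0>0$ small and $X_0>0$ large. We follow the orbits from the end to $x=x_0$, along a fixed path on which the line avoids $D$. This changes the data by $O(\epsilon)$. We then follow the segment from $x_0$ to $\eta X_0$. On it, $\epsilon V$ and $\epsilon\nabla_yV$ are $O((\eta/x)^k)$. So $p_x$ stays close to $v_x$, and the derivatives of the data in $x$ are $O((\eta/x)^k)$. The integral of this bound is $O(\eta)$, because $k\geq2$. The transition map from the end to $x=\eta X_0$ is therefore $\Phi=\mathrm{id}+O(\eta)$. By Cauchy's inequalities, this estimate also holds for derivatives on a smaller neighbourhood.

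\emph{A loop near the pole.} Put $x=\eta X$. Let $X$ follow a fixed closed loop $\beta$, based at $X_0$, on the curve
$$p_x^2=v_x^2+2g(y^*)X^{-k},\qquad Xp_x\neq0 .$$
In the variable $X$, system \eqref{wall} is holomorphic in $\eta$ at $0$, and the derivatives of $y$ and $p_y$ are $O(\eta)$. The return map has the form $\Psi=\mathrm{id}+\eta Y+O(\eta^2)$. The $p_y$-component of $Y$ is $\nabla g(z)\oint_\beta X^{-k}dX/p_x=\nabla A(z)$, where
$$A(z)=\oint_\beta\sqrt{v_x^2+2g(z)X^{-k}}\,dX=v_x\Bigl(\frac{-2g(z)}{v_x^2}\Bigr)^{1/k}\oint\sqrt{1-\xi^{-k}}\,d\xi .$$
We choose $\beta$ so that the last integral surrounds the arc of the unit circle joining the branch points $1$ and $e^{2i\pi/k}$. Pushing this arc to infinity along two rays shows that the integral equals
$$\pm2(e^{2i\pi/k}-1)\Bigl(1+\int_1^\infty\bigl(1-\sqrt{1-\xi^{-k}}\bigr)d\xi\Bigr)\neq0 .$$

\emph{Return to infinity.} We go back along the first path. This defines a scattering map, which acts on the data by $\Phi^{-1}\Psi\Phi=\mathrm{id}+\eta Y+O(\eta^2)$. Together with $v'\cdot v'=v\cdot v$, this gives
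$$v'=v+\eta\frac{\partial}{\partial b}A(b_y-b_xv_y/v_x)+O(\eta^2).$$
By \eqref{cond}, the function $g^{1/k}$ is affine in the direction $w=u_y-u_xv_y/v_x$. So $g(z+sw)$ is the $k$-th power of an affine function of $s$. Its degree is less than $k$, so it is constant.

The directions along which $g$ is constant form a proper subspace, which does not depend on $v$. Let $e\neq0$ be orthogonal to it. We have proved that $v_x\,(e\cdot u_y)=u_x\,(e\cdot v_y)$ for all $v\notin D$. Thus $\nu(s)=(s,e)$ is a fan, a contradiction.
\end{proof}

\subsection{Proof of Theorems \ref{main2} and \ref{main3}}

\begin{proof}[Proof of Proposition \ref{propmain}]
If a branch of $V$ has a fan, we apply Lemmas \ref{lemreal} and \ref{lemind}. Otherwise, Lemmas \ref{lemrat}, \ref{lemsecond} and \ref{lempole} give $V=\sum a_j/(\ell_j\cdot q)$, with real $\ell_j$ and $a_j\in\R^*$. Then, for $i\neq j$,
$$\psi_j=\frac{a_j\ell_j}{(\ell_j\cdot v)\,\ell_j\cdot(b+tv)},\qquad T_{ij}=\frac{a_ia_j\,(\ell_i\cdot\ell_j)}{(\ell_i\cdot v)(\ell_j\cdot v)\,d_{ij}} .$$
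Since $T_{ij}=0$, the vectors $\ell_j$ are pairwise orthogonal, and $V$ is a Kepler sum.
\end{proof}

Propositions \ref{propglob} and \ref{propmain} show that an integrable potential as in Theorem \ref{main2} or Theorem \ref{main3} is a Kepler sum. The converse was checked in section \ref{secEx}. This proves both theorems.

\section{Conclusion}

Among real tame potentials of degree $-1$ with a Darboux point, integrability occurs only for uncoupled Kepler problems. In particular, the eigenvalues $5,9,14,\dots$ never occur in this class, in any dimension. The proof uses solutions far from the homothetic orbit. It therefore says nothing on the finer conjecture of \cite{C} that these eigenvalues are already excluded by the variational equations of order $5$ or $7$.

We have not been able to remove tameness from Theorem \ref{main2}. By Proposition \ref{propneg}, it is unnecessary at a real Darboux point whose normal eigenvalues are negative. In general, one would have to show that the first integrals force $V$ to continue outside an algebraic hypersurface, with moderate growth.

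Two other questions are left open here. The first is the classification of complex potentials in dimension $n\geq3$. The second is whether a real algebraic potential without Darboux points can have a complete set of transcendental first integrals, as the logarithmic potential of section \ref{secEx} does.

\end{document}
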